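\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[centering,margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem*{thmoneprime}{Theorem 1'}
\newtheorem{lem}{Lemma}

\def\eps{\epsilon}
\def\ga{\gamma}
\def\X{\mathcal{X}_k}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}

\title[On the growth gap]{On the growth gap for residually solvable groups \\ and groups acting on rooted trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finitely generated residually solvable group whose growth is bounded by $e^{n^\beta}$ for some $\beta<1/2$ is virtually nilpotent. The same holds for groups acting faithfully on rooted trees of bounded degree. The threshold $1/2$ is the one predicted by Grigorchuk's Gap Conjecture. The proof rests on a construction of laws of almost linear length for permutation groups.
\end{abstract}

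\maketitle

\section{Introduction}

A finitely generated group has polynomial growth exactly when it is virtually nilpotent \cite{Gro81}. Since the discovery of groups of intermediate growth \cite{Gri84}, a central problem has been to find how slowly the remaining groups can grow. It is usual to measure this by comparison with the functions $e^{n^\alpha}$. The first Grigorchuk group has exponent $\alpha=0.767\ldots$ \cite{Bar98,EZ20}, and Benli, Grigorchuk and Vorobets \cite{BGV14} showed that a random member of Grigorchuk's family admits an upper bound with $\alpha<1$.

As is pointed out in \cite{BGV14}, no such bound can hold with $\alpha<1/2$. The reason is algebraic. These groups are residually finite $p$-groups, and the graded group algebra gives the lower bound $e^{\sqrt n}$ \cite{Gri89}. The same bound holds for every residually nilpotent group that is not virtually nilpotent \cite{LM91}. Grigorchuk's \emph{Gap Conjecture} \cite{Gri91} predicts that the residual hypothesis is unnecessary. Its version \emph{with parameter} $\beta$ says that growth slower than $e^{n^\beta}$ is polynomial, so that the original conjecture is the case $\beta=1/2$; see \cite{Gri14,Gri26}. For arbitrary groups it is open for every $\beta>0$. A much smaller gap was established by Shalom and Tao \cite{ST10}.

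The group algebra method sees only nilpotent quotients, and the results that go substantially beyond it have smaller parameters. For residually solvable groups Wilson \cite{Wil05,Wil11} obtained $\beta=1/6$, and Eberhard and Maini \cite{EM25} obtained every $\beta<1/4$. For groups acting faithfully on rooted trees of bounded degree, the existence of some positive parameter was proved only recently, by Eberhard, Maini, Sabatini and Tracey \cite{EMST26}.

In this paper we prove the conjecture with every parameter $\beta<1/2$ in both classes. Thus in these classes no growth exponent lies strictly between $0$ and $1/2$. We do not settle the endpoint $\beta=1/2$.

\section{Statement of main results}

Fix an integer $k\ge2$. Let $\X$ be the class of finite groups all of whose nonabelian composition factors have order at most $k$. There is no restriction on the abelian factors. The class is closed under subgroups, quotients and extensions. We write $\ga_G$ for the growth function of a finitely generated group $G$, and $f\preceq g$ if $f(n)\le g(Cn)$ for some $C$ and all $n\geq1$.

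\begin{thm}\label{main}
Let $G$ be a finitely generated group that is residually in $\X$. If $\ga_G(n)\preceq e^{n^\beta}$ for some $\beta<1/2$, then $G$ is virtually nilpotent.
\end{thm}

Equivalently, such a group either has polynomial growth or satisfies
$$\limsup_{n\to\infty}\frac{\log\log\ga_G(n)}{\log n}\ge\frac12 .$$
The threshold does not depend on $k$. The main consequences are the following.

\begin{thmoneprime}
Let $G$ be a finitely generated group with $\ga_G(n)\preceq e^{n^\beta}$ for some $\beta<1/2$. Then $G$ is virtually nilpotent in each of these cases:
\begin{itemize}
\item[a)] $G$ is residually solvable;
\item[b)] $G$ acts faithfully on a rooted tree of bounded degree (for instance, $G$ is generated by a finite automaton);
\item[c)] $G$ is left-orderable.
\end{itemize}
\end{thmoneprime}

Theorem \ref{main} is derived from a statement about finite groups. Call a sequence $g_1,\dots,g_m$ \emph{irredundant} if $g_i\notin\langle g_1,\dots,g_{i-1}\rangle$ for all $i$. For a group with a given finite generating set, let $\mu(r)$ be the largest number of terms in an irredundant sequence of elements of word length at most $r$. A growth bound with $\beta<1/2$ implies $\mu(r)=O(r^\theta)$ with $\theta=\beta/(1-\beta)<1$.

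Call a finite group $P$ \emph{basic} if it has a unique minimal normal subgroup $V$ and $C_P(V)\le V$. The subgroup $V$ is a direct product of $d$ isomorphic simple groups, abelian or not. We call $d$ the \emph{rank} of $P$.

\begin{thm}\label{rank}
For all $A\ge1$ and $0<\theta<1$ there is $d_0=d_0(k,A,\theta)$ with the following property. If a basic group $P\in\X$ has a generating set for which $\mu(r)\le Ar^\theta$ for all $r\ge1$, then the rank of $P$ is at most $d_0$.
\end{thm}

To prove this we find a nontrivial element of $V$ of length at most $d^{1+\eps}$, with $\eps$ arbitrarily small. The strategy of looking for a short element in a large chief factor is Wilson's, and it is also followed in \cite{EM25}. There the element is obtained by descending a normal series with commutators, and each step multiplies the length by a constant. Since the number of steps can be proportional to $\log d$, a fixed power of $d$ is lost. We avoid the loss by taking many steps at once, using the next result. A \emph{law} of a group is a nontrivial element of a free group that vanishes identically on it.

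\begin{thm}\label{law}
For every $\eps>0$ there is $C=C(k,\eps)$ such that every transitive permutation group of degree $n$ in $\X$ has a law in two variables of length at most $Cn^{1+\eps}$.
\end{thm}

A law of a quotient produces elements of the kernel, but they may all be trivial. This is a serious danger for torsion groups, because our laws are built from powers. The last theorem excludes it in exactly the situation where commutators are too expensive. The \emph{height} $h(N)$ is a variant of the derived length, defined in Section \ref{prelim}; the two agree for solvable groups.

\begin{thm}\label{nolaw}
For all $\kappa>0$ and $m\ge1$ there is $D_0=D_0(k,\kappa,m)$ with the following property. Let $N\in\X$ be a permutation group of degree $n$ with $h(N)\ge\max\{D_0,\kappa\log n\}$, and let $S$ generate $N$. Then for every nontrivial reduced word $v(x,y)$ of length at most $m$ there are $w\in S$ and $g_1,g_2\in N$ such that
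$$v([w,g_1],[w,g_2])\ne1 .$$
\end{thm}

\section{Preliminaries}\label{prelim}

Groups act on the right, $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. Logarithms are to base $2$. The word length of $g$ is $|g|$, and the normal closure of $w$ is $N_w$. If $H$ preserves a set $Y$, then $H^Y$ is the permutation group induced on $Y$. By Schreier's lemma, a subgroup of index $m$ has coset representatives of length less than $m$ and generators of length less than $2m$.

Apart from textbook facts about finite groups, for which we refer to \cite{Asc00,DH92}, we use the following results.

\begin{thm}\label{known}\mbox{}
\begin{enumerate}
\item A finitely generated virtually solvable group of subexponential growth is virtually nilpotent.
\item A finitely generated residually nilpotent group with $\ga_G(n)\preceq e^{n^\beta}$ for some $\beta<1/2$ is virtually nilpotent.
\item There is $c_0=c_0(k)$ such that a primitive permutation group of degree $n$ in $\X$ has order at most $n^{c_0}$.
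\item In an amenable left-orderable group every nontrivial finitely generated subgroup maps onto $\mathbb Z$.
\item A subdirect product of finitely many nonabelian finite simple groups $T_i$, $i\in I$, is a direct product of diagonal subgroups, one for each part of a partition of $I$.
\end{enumerate}
\end{thm}

\begin{proof}
See, respectively, \cite{Mil68,Wol68}, \cite{Gri89,LM91}, \cite{BCP82}, \cite{Mor06} and \cite{Sco80}.
\end{proof}

\subsection*{Irredundant sequences}

The following argument goes back to Milnor \cite{Mil68}.

\begin{lem}\label{chain}
Let $G$ be a group with a finite generating set.
\begin{itemize}
\item[a)] If $\ga_G(n)\preceq e^{n^\beta}$ with $0<\beta<1/2$, then $\mu(r)\le Ar^\theta$ for some $A$ and all $r\ge1$, where $\theta=\beta/(1-\beta)<1$. The same inequality holds in every quotient of $G$.
\item[b)] If $w\ne1$, $|w|\le\ell$ and $\mu(3\ell)<\ell$, then $N_w$ is generated by at most $\mu(3\ell)$ conjugates of $w$, each of length at most $3\ell$.
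\end{itemize}
\end{lem}

\begin{proof}
a) If $g_1,\dots,g_m$ is irredundant, the products $g_1^{e_1}\cdots g_m^{e_m}$ with $e_i\in\{0,1\}$ are distinct, as one sees from the last position where two exponent sequences differ. Hence $\mu(r)\le\log\ga_G(r\mu(r))\le C(r\mu(r))^\beta$. Any lift of an irredundant sequence is irredundant.

b) Put $K_j=\langle w^g: |g|\le j\rangle$. If $K_0<K_1<\dots<K_{\lfloor\ell\rfloor}$, we obtain an irredundant sequence of more than $\ell$ elements of length at most $3\ell$. So $K_j=K_{j+1}$ for some $j<\ell$, and then $K_j=N_w$. Now discard redundant generators.
\end{proof}

\subsection*{Towers}

Let $H$ act transitively on a finite set $X$. A maximal chain of invariant partitions gives a \emph{tower} of transitive $H$-sets
$$X=X_t\to X_{t-1}\to\dots\to X_0=\{\ast\}.$$
We write $n_i=|X_i|$, and $H_i$ for the kernel of the action on $X_i$. For $i<j$ the stabilizer of a point of $X_i$ acts transitively on the fiber of $X_j\to X_i$ over this point. The fiber has $n_j/n_i$ elements, and the action is primitive if $j=i+1$.

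Suppose that $n_t\le n$ and $\eta>0$. Then $[0,t]$ can be cut into at most $2/\eta+1$ consecutive intervals $[a,b]$ such that
\begin{equation}\label{cut}
n_b/n_a\le n^\eta\qquad\text{or}\qquad b=a+1 .
\end{equation}
Indeed, if each interval is taken as long as possible, then any two consecutive intervals together have ratio greater than $n^\eta$.

\subsection*{Height}

For a finite group $H$ let $R(H)$ be the intersection of all normal subgroups with nonabelian simple quotient, with $R(H)=H$ if there are none. Put $\partial H=H'\cap R(H)$. This is the smallest normal subgroup whose quotient is a direct product of an abelian group and nonabelian simple groups. Such products form a class closed under quotients, normal subgroups and subdirect products. Therefore $\partial$ commutes with epimorphisms, and $\partial K\le\partial H$ whenever $K\lhd H$.

The \emph{height} $h(H)$ is the least $s$ with $\partial^sH=1$. We have $h(H)\le\log|H|$, and $h(K)\le h(H)\le h(K)+h(H/K)$ for $K\lhd H$. The height of a subdirect product is the largest height of a factor.

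A subgroup of $\GL_n(p)$ is \emph{primitive} if it is irreducible and permutes the summands of no proper direct decomposition. The next two lemmas are of a standard kind; we include proofs for completeness.

\begin{lem}\label{linear}
A primitive subgroup $H\in\X$ of $\GL_n(p)$ has a normal series with four factors, three of which are abelian, while the fourth embeds in $\Aut(L)$ for a group $L$ of order at most $n^{2+\log k}$.
\end{lem}

\begin{proof}
By Clifford's theorem every normal subgroup of $H$ acts homogeneously. So it has a faithful absolutely irreducible representation of degree at most $n$, and it is cyclic if it is abelian. Let $Z$ be a maximal abelian normal subgroup and $C=C_H(Z)$. Then $H/C$ is abelian, and every abelian normal subgroup of $H$ inside $C$ lies in $Z$. Let $F^*=FE$ be the generalized Fitting subgroup of $C$, where $F$ is the Fitting subgroup and $E$ is a central product of $m$ quasisimple groups. Then $C_C(F^*)=Z(F^*)=Z(F)=Z$.

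If $F$ had class at least $3$, the penultimate nontrivial term of its lower central series would be abelian and not central. So $F$ has class at most $2$, whence $|F:Z|\le n^2$. A faithful absolutely irreducible representation of $E$ is a tensor product of $m$ factors of dimension at least $2$, so $2^m\le n$. Thus $L=F^*/Z$ has order at most $n^2k^{\log n}$. Let $C_1$ be the kernel of the action of $C$ on $L$. Then $C_1/Z$ embeds in $\operatorname{Hom}(L,Z)$, and $1\le Z\le C_1\le C\le H$ is the required series.
\end{proof}

\begin{lem}\label{bounds}
There is $c=c(k)\ge1$ such that the following hold for $H\in\X$, where $\lambda(n)=c\log\log(4n)$.
\begin{itemize}
\item[a)] If $H$ is a permutation group whose orbits have at most $n$ points, then $h(H)\le c\log n$. If moreover $H$ is transitive, its exponent is at most $n^c$.
\item[b)] If $H$ is a primitive permutation group of degree $n$, or a primitive subgroup of $\GL_n(p)$, then $h(H)\le\lambda(n)$.
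\item[c)] Let $H$ be basic of rank $d$, with minimal normal subgroup $V$. Then $H$ acts transitively on a set $X$ with $|X|\le d$ in such a way that the kernel $K$ contains $V$ and $h(K/V)\le\lambda(d)$. Also, $H$ has at most $cd^2$ nonabelian composition factors.
\end{itemize}
\end{lem}

\begin{proof}
All implied constants depend only on $k$.

a) We may assume that $H$ is transitive. In a tower, $H_i/H_{i+1}$ is a subdirect product of copies of a subgroup of a primitive group of degree $n_{i+1}/n_i$. By Theorem \ref{known}(3) it has height at most $c_0\log(n_{i+1}/n_i)$ and exponent at most $(n_{i+1}/n_i)^{c_0}$. Combine these bounds over all $i$.

b) First let $H\le\GL_n(p)$ be irreducible. Choose a direct decomposition, permuted by $H$, with as many summands as possible. Then $H$ is transitive on the summands, and the stabilizer of a summand induces a primitive linear group on it. Lemma \ref{linear} and part a), applied to the actions on $L$ and on the summands, give $h(H)=O(\log 2n)$.

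Next let $H\in\X$ be arbitrary. It induces a group of height $O(\log\log 4|H|)$ on each chief factor. For an abelian factor this was just proved. For a nonabelian factor apply a) to the action on the union of its simple factors, which has at most $k\log|H|$ elements. The intersection of the centralizers of the chief factors is nilpotent of class at most $\log|H|$. Hence
$$h(H)=O(\log\log4|H|).$$
Now b) follows from Theorem \ref{known}(3), Lemma \ref{linear} and the bound $|\Aut(L)|\le|L|^{\log|L|}$.

c) If $V=T^d$ is nonabelian, let $X$ be the set of its simple factors. Then $K\le\Aut(T)^d$ with $|T|\le k$, so $K$ has bounded height and $O(d)$ composition factors. If $V$ is abelian, then $H/V$ is an irreducible subgroup of $\GL_d(p)$. Let $X$ be the set of summands chosen above. Then $K/V$ is a subdirect product of $|X|$ normal subgroups of primitive linear groups of dimension at most $d$. So b) bounds its height, and by Lemma \ref{linear} it has $O(d\log^22d)$ nonabelian composition factors. In both cases $H/K$ has at most $\log d!$ composition factors.
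\end{proof}

In particular, in any tower of a group in $\X$,
\begin{equation}\label{layers}
h(H_i/H_j)\le c\log(n_j/n_i),\qquad h(H_i/H_{i+1})\le\lambda(n_{i+1}/n_i).
\end{equation}

\section{Proof of Theorems \ref{main} and 1'}

In this section we assume Theorem \ref{rank}. Let $G$ be as in Theorem \ref{main}. By Lemma \ref{chain}a) and Theorem \ref{rank}, the basic quotients of $G$ in $\X$ have bounded rank. By Lemma \ref{bounds} their heights are at most some $s$.

Every finitely generated subgroup of $G$ satisfies the same growth hypothesis, so by Lemma \ref{chain} its commutator subgroup is finitely generated. Put $G_0=G$. Let $G_{i+1}$ be the commutator subgroup of the intersection of all normal subgroups of index at most $k$ in $G_i$. By induction $G_i$ is finitely generated and normal, $G/G_i$ is virtually polycyclic, and the image of $G_i$ in any quotient $Q\in\X$ lies in $\partial^iQ$. So $G_s$ has trivial image in every basic quotient in $\X$.

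A finite primitive permutation group is either basic or has two minimal normal subgroups, each the centralizer of the other \cite[A.15.2]{DH92}. In the second case it is a subdirect product of two basic groups. Hence the image of $G_s$ in any quotient $Q\in\X$ lies in all maximal subgroups of $Q$. The Frattini subgroup of $Q$ is nilpotent, so $G_s$ is residually nilpotent. By Theorem \ref{known}(2) it is virtually nilpotent. Then $G$ is virtually polycyclic, and Theorem \ref{known}(1) completes the proof of Theorem \ref{main}.

We turn to Theorem 1'.

\smallskip
\textbf{Part a)} By Theorem \ref{known}(1), the solvable quotients of $G$ are virtually nilpotent, hence residually finite. So $G$ is residually in $\X$.

\smallskip
\textbf{Part b)} If the vertices have degree at most $m$, the groups induced on the levels belong to $\X$ with $k=m!$.

\smallskip
\textbf{Part c)} Let $K$ be the intersection of the derived series of $G$. By a), $G/K$ is virtually nilpotent. Its solvable quotients therefore have bounded derived length, so $K$ is a term of the derived series. Thus $K$ is perfect and finitely generated. Since $G$ is amenable, Theorem \ref{known}(4) gives $K=1$. \qed

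\section{Proof of Theorem \ref{rank}}

In this section we assume Theorems \ref{law} and \ref{nolaw}. The constants $C_1,C_2,C_3\ge1$ depend only on $k$.

The first lemma is needed only for nonsolvable groups. Isolating a simple factor by balanced commutators is a device familiar from the work of Babai and Seress \cite{BS92}.

\begin{lem}\label{isolate}
Let $N\in\X$ be generated by $S$. Let $\phi_1,\dots,\phi_M$, where $M\ge1$, be the projections onto all nonabelian simple quotients of $N$. Then some element of $S$-length at most $C_1\log^2(2M)$ has nontrivial image under exactly one $\phi_i$.
\end{lem}

\begin{proof}
Say that $S'\subset S$ \emph{separates} $i$ and $j$ if the restrictions of $\phi_i$ and $\phi_j$ to $\langle S'\rangle$ have different kernels. The joint image of $\phi_i$ and $\phi_j$ has order at most $k^2$, so distinct indices are separated by a set of at most $2\log k$ elements.

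Let $J_0$ be the set of indices whose quotient has the largest order. As long as $|J_a|>1$, choose such a set $S_a$ separating two members of $J_a$, and let $J_{a+1}$ be a smallest class of members of $J_a$ not separated by $S_a$. After $b\le\log M$ steps one index remains, say $1$. Put $T=\phi_1(N)$ and $S_b=\varnothing$. Choose $S_*\subset S$ with $|S_*|\le\log k$ whose image generates $T$.

For $0\le a\le b$ let $F$ be the free group on $S_a\cup S_*$, and let $\psi:F\to T$ be induced by $\phi_1$. Every normal subgroup of $F$ of index at most $|T|$, other than $\ker\psi$, maps onto $T$. Since $T$ is perfect, so does the intersection of these finitely many subgroups. Take a shortest word $u_a$ in the intersection with $\psi(u_a)\ne1$. Its length is bounded in terms of $k$, because there are finitely many possibilities for $(F,\psi)$. By construction, each $\phi_j$ with $j\ne1$ kills at least one $u_a$.

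If $\phi_1(u)$ and $\phi_1(u')$ are nontrivial, then $\phi_1([u,(u')^g])\ne1$ for some $g$ of $S_*$-length at most $k$. Combine $u_0,\dots,u_b$ in pairs in this way, in $\lceil\log(b+1)\rceil$ rounds. Each round changes the bound on the length from $x$ to $4x+4k$. The resulting element has length $O((b+1)^2)$ and survives only under $\phi_1$.
\end{proof}

Now let $P$ be as in Theorem \ref{rank}, with minimal normal subgroup $V$ and rank $d$. We assume that $d$ is large in terms of $k,A,\theta$, and $o(1)$ refers to $d\to\infty$ with these parameters fixed. Choose $\eps>0$ with $\theta(1+2\eps)<1$. Choose $\ell_0\ge1$ such that $A(3\ell)^\theta<\ell$ for $\ell\ge\ell_0$, so that Lemma \ref{chain}b) applies to all such $\ell$.

Fix a tower for the set $X$ of Lemma \ref{bounds}c), with kernels $P=P_0\ge\dots\ge P_t\ge V$. Every nontrivial normal subgroup of $P$ contains $V$, and equals $V$ if it is abelian.

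\begin{lem}\label{step}
Let $w\ne1$, $|w|\le\ell$, $\ell\ge\ell_0$ and $N=N_w$.
\begin{itemize}
\item[a)] $N'V$ contains a nontrivial element of length at most $12\ell$.
\item[b)] $(\partial N)V$ contains a nontrivial element of length at most $C_2\ell\log^2d$.
\item[c)] Suppose that $a<b$, $w\in P_a$, and some chief factor of $N^{X_b}$ is a product of more than $2k$ nonabelian simple groups. Then $(\partial N)V$ contains a nontrivial element of length at most $C_2\bigl(\ell+n_a(n_b/n_a)^{C_2}\bigr)$.
\end{itemize}
\end{lem}

\begin{proof}
By Lemma \ref{chain}b), $N$ is generated by a set $S$ of elements of length at most $3\ell$.

a) If $N$ is abelian, then $w\in V$. Otherwise take the commutator of two noncommuting elements of $S$.

Since $R(N)'\le\partial N$, part a) shows that in b) and c) it is enough to find a short nontrivial element of $R(N)V$.

b) We may assume that $R(N)\ne N$. We use the notation of Lemma \ref{isolate}; here $M\le cd^2$. That lemma gives $u\in N$ of length at most $\ell'=3C_1\ell\log^2(2M)$ which survives under exactly one $\phi_i$. The conjugates of $u$ in $P$ have the same property, and those of length at most $3\ell'$ generate $N_u$. Let $K_i$ be generated by those among them that survive under $\phi_i$.

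Suppose that $R(N)$ has no nontrivial element of length at most $12k\ell'$. For $i\ne j$ the commutator of a generator of $K_i$ with a generator of $K_j$ lies in $R(N)$, so $K_i$ and $K_j$ commute. The subgroup $K_i\cap\ker\phi_i$ lies in $R(N)$ and has index at most $k$ in $K_i$, so it is trivial by Schreier's lemma. Hence $N_u\cap R(N)=1$. As $V\le N_u$, this forces $R(N)=1$. Then $N$ is a direct product of nonabelian simple groups, hence a product of minimal normal subgroups of $P$. So $w\in N=V$.

c) Let $T_1\times\dots\times T_m$ be the given chief factor. Since $N$ permutes the $T_i$ transitively, we can choose successively $s_1,\dots,s_{2k}\in S$ so that $T_1^{s_1}\ne T_1$ and the orbit $O$ of $T_1$ under $\langle s_1,\dots,s_{2k}\rangle$ has more than $2k$ members. Let $g_1,\dots,g_k\in N$ represent all elements of $T_1$, and let $K$ be generated by the $3k$ elements $s_i$ and $[s_1,g_j]$.

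Pass to the quotient of $N^{X_b}$ in which the chief factor is a normal subgroup. There the normal closure $E$ of the elements $[s_1,g_j]$ in the image of $K$ is a subdirect product of the members of $O$. It contains an element with exactly two nontrivial coordinates. By Theorem \ref{known}(5), $E$ is a product of more than $k$ diagonal subgroups, which $K$ permutes transitively. So $K^{X_b}$ has a chief factor of order greater than $k$.

Let $F$ be free of rank $3k$, and let $U$ be the intersection of its normal subgroups of index at most $k$. Fix a finite generating set of $U$. All chief factors of $F/U$ have order at most $k$, so for one of these generators $u$ the element
$$u(s_1,\dots,s_{2k},[s_1,g_1],\dots,[s_1,g_k])$$
moves a point $z\in X_b$. Expand this element as a word in the $s_i$ and $g_j$, and follow $z$ along the word. The trajectory has boundedly many points, all in one fiber of $X_b\to X_a$. So its pointwise stabilizer in $P$ has index at most $n_a(n_b/n_a)^{C}$, with $C=C(k)$. Replace each $g_j$ by an element of $P$ that agrees with it on the trajectory and has length less than this index. The new value of $u$ still moves $z$. Its arguments still belong to $N$, so it lies in $R(N)$.
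\end{proof}

The next lemma is the heart of the argument.

\begin{lem}\label{window}
Put $\eta=\eps/C_2$. Suppose that $a<b$ and $n_b/n_a\le d^\eta$, and that $P_a$ contains a nontrivial element of length at most $L$, where $L\ge n_ad^\eps$. Then $P_b$ contains a nontrivial element of length at most $d^{o(1)}L(n_b/n_a)^{1+\eps}$.
\end{lem}

\begin{proof}
A bar denotes the image in $P/P_b$. Put $s=\lceil c\log(2k^2)\rceil$ and $J=(C_2\log^2d)^s=d^{o(1)}$. For $w\ne1$ define
$$\pi(w)=\begin{cases}|w|/J&\text{if }\overline{N_w}\text{ is solvable,}\\ |w|&\text{otherwise.}\end{cases}$$

\emph{A single step.} Let $C_3=\max\{12,2C_2\}$. We claim that if $1\ne w\in P_a$ and $\pi(w)\le\ell$, where $\ell\ge L$, then there is $w'$ with
\begin{equation}\label{cheap}
1\ne w'\in N_w,\qquad \overline{w'}\in\partial\overline{N_w},\qquad\pi(w')\le C_3\ell .
\end{equation}
If $\overline{N_w}$ is solvable, use Lemma \ref{step}a). If it has a chief factor with more than $2k$ nonabelian simple factors, use Lemma \ref{step}c), noting that $n_a(n_b/n_a)^{C_2}\le L$. In the remaining case $\overline{N_w}$ induces a group of height at most $s$ on each of its nonabelian chief factors, by Lemma \ref{bounds}a). So $\partial^s\overline{N_w}$ centralizes all these factors and is therefore solvable. Applying Lemma \ref{step}b) $s$ times gives $w'$ with $|w'|\le J\ell$ and $\overline{N_{w'}}\le\partial^s\overline{N_w}$. Hence $\pi(w')\le\ell$, and \eqref{cheap} is proved.

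Iterating \eqref{cheap} shows that, for $a\le j\le b$,
\begin{equation}\label{iterate}
P_j\text{ contains }w'\ne1\text{ with }\pi(w')\le C_3^{e}\ell,\quad\text{where }e=h(N_w^{X_j}).
\end{equation}

\emph{Choice of constants.} Put $\kappa=1/\log C_3$. Since $\lambda(r)=o(\log r)$, there is an increasing function $\Theta:\mathbb N\to\mathbb N$ such that
$$\kappa\log r'\le c\log r+\lambda(r')\quad\text{implies}\quad r'\le\Theta(r).$$
By Theorem \ref{law} there is an integer $q\ge2$ such that every transitive group in $\X$ of degree $r\ge q$ has a law in two variables of length at most $r^{1+\eps}/4$. Put $m=\lceil\Theta(q)^{1+\eps}\rceil$, and choose an integer $Q\ge q$ with $\kappa\log Q\ge D_0(k,\kappa,m)$. These constants depend only on $k$ and $\eps$, so we may assume that $d^\eps\ge\max\{\ell_0,\Theta(Q)!\}$.

\emph{The induction.} Put $\ell_i=L(n_i/n_a)^{1+\eps}$. Call $i\in[a,b]$ \emph{good} if $P_i$ contains $w\ne1$ with $\pi(w)\le\ell_i$. The index $a$ is good. Let $i$ be the largest good index, let $w$ be a corresponding element, and put $N=N_w$ and $r_j=n_j/n_i$. We shall show that $r_b<Q$. Then \eqref{layers} and \eqref{iterate} give a nontrivial element of $P_b$ of length at most $JC_3^{c\log Q}\ell_i$, which proves the lemma.

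Suppose that $r_b\ge Q$. If $h(N^{X_j})\le\kappa\log r_j$ for some $j\in(i,b]$, then \eqref{iterate} gives $1\ne w'\in P_j$ with $\pi(w')\le r_j\ell_i\le\ell_j$, contrary to the choice of $i$. So
\begin{equation}\label{dense}
h(N^{X_j})>\kappa\log r_j\qquad(i<j\le b).
\end{equation}
By \eqref{layers} we also have $h(N^{X_j})\le c\log r_{j-1}+\lambda(r_j)$. Therefore $r_j\le\Theta(r_{j-1})$, and there are $j,j'\in(i,b]$ with
$$q\le r_j\le\Theta(q),\qquad Q\le r_{j'}\le\Theta(Q).$$

Let $v$ be a law of length at most $r_j^{1+\eps}/4$ for the group induced on a fiber of $X_j\to X_i$ by its stabilizer. All fibers give isomorphic groups, so
\begin{equation}\label{kill}
v(x,y)\in P_j\qquad\text{for all }x,y\in P_i .
\end{equation}

By \eqref{dense}, some fiber $\Delta$ of $X_{j'}\to X_i$ satisfies $h(N^\Delta)>\kappa\log|\Delta|\ge D_0$. Apply Theorem \ref{nolaw} to $N^\Delta$, with the generating set formed by all $P$-conjugates of $w$. After conjugating, and replacing $\Delta$ by a translate, we obtain $g_1,g_2\in N$ such that $v([w,g_1],[w,g_2])$ acts nontrivially on $\Delta$.

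The pointwise stabilizer of $\Delta$ in $P$ has index at most $n_i|\Delta|!\le n_id^\eps\le\ell_i$. So there are $f_1,f_2\in P$ of length at most $\ell_i$ that agree with $g_1,g_2$ on $\Delta$. Put
$$w'=v([w,f_1],[w,f_2]).$$
This element acts nontrivially on $\Delta$. It lies in $N$, and in $P_j$ by \eqref{kill}. Its length is at most $\frac12r_j^{1+\eps}(|w|+\ell_i)$. Since $\overline{N_{w'}}$ is solvable whenever $\overline{N}$ is, we get $\pi(w')\le r_j^{1+\eps}\ell_i=\ell_j$. So $j$ is good, a contradiction.
\end{proof}

We can now finish the proof of Theorem \ref{rank}. Cut $[0,t]$ into at most $2/\eta+1$ intervals as in \eqref{cut}, with $n=d$. We claim that at every endpoint $i$ the group $P_i$ contains a nontrivial element of length at most $d^{\eps+o(1)}n_i^{1+\eps}$. For $i=0$ take a nontrivial generator. An interval of ratio at most $d^\eta$ is handled by Lemma \ref{window}. An interval $[a,a+1]$ is handled by at most $\lambda(d)$ applications of Lemma \ref{step}b), in view of \eqref{layers}. They multiply the bound on the length by at most
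$$(C_2\log^2d)^{\lambda(d)}=d^{o(1)}.$$
The number of intervals is bounded, so the claim follows.

Since $h(P_t/V)\le\lambda(d)$, the same argument takes us from $P_t$ to $V$. So $V$ contains an element $w\ne1$ of length at most $\ell=d^{1+2\eps+o(1)}$. If $V$ is nonabelian, Lemmas \ref{chain}b) and \ref{isolate} allow us to assume that $w$ lies in a single simple factor. In either case at least $d$ conjugates of $w$ are needed to generate $V=N_w$. By Lemma \ref{chain}b),
$$d\le\mu(3\ell)\le A(3\ell)^\theta=d^{\theta(1+2\eps)+o(1)}.$$
This is impossible for large $d$. \qed

\section{Proof of Theorem \ref{law}}

Let $H\in\X$ be transitive of degree $n$, and fix a tower and $\eta>0$. Here $o(1)$ refers to $n\to\infty$ with $k$ and $\eta$ fixed. Let $F$ be the free group on $x,y$. Say that $z\in F$ \emph{reaches level} $i$ if $z\notin\langle x\rangle$ and all values of $z$ in $H$ belong to $H_i$. Such a word does not commute with $x$, so $x$ and $z$ freely generate a free subgroup of $F$.

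The \emph{balanced commutator} of $u_1,\dots,u_m$ is obtained by taking commutators in pairs, in $\lceil\log m\rceil$ rounds. It is a nontrivial word of length at most $2m^2$ in the symbols $u_l$, and it vanishes when any one of them does. Balanced commutators of powers are a standard source of laws; see \cite{KT16}. The point here is that the powers need only be about as large as cycle lengths, which may be far smaller than element orders.

\begin{lem}\label{reach}
Let $[a,b]$ satisfy \eqref{cut}. If $z$ reaches level $a$, then some word of length at most $n^{o(1)}(|z|+n^{1+c\eta})$ reaches level $b$.
\end{lem}

\begin{proof}
Suppose first that $n_b/n_a\le n^\eta$. Let $E$ be the exponent of the group induced on a fiber of $X_b\to X_a$ by its stabilizer. By Lemma \ref{bounds}a), $E\le n^{c\eta}$. Let $e_1,\dots,e_m$ be those divisors of the exponent of $H$ that do not exceed $n$. The exponent is at most $n^c$, so the usual bound for the number of divisors gives $m=n^{o(1)}$. Let $z'$ be the balanced commutator of
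$$u_l=z^{-l}x^{e_lE}z^l,\qquad l=1,\dots,m.$$
Its length is at most $2m^2(2m|z|+nE)$. The conjugates $z^{-l}xz^l$, $l\ge0$, are free generators of a subgroup, so $z'\notin\langle x\rangle$.

Give $x$ and $y$ values in $H$. Let $Y\subset X_b$ be the preimage of a cycle of $x$ on $X_a$. Both $x$ and $z$ preserve $Y$, because $z\in H_a$. Hence all the $u_l$ preserve $Y$. The length of the cycle is some $e_l$, and the corresponding $u_l$ acts trivially on $Y$. So $z'$ acts trivially on $Y$. These sets cover $X_b$, and thus $z'\in H_b$.

Now suppose that $b=a+1$. Then $s=h(H_a/H_b)\le\lambda(n)$. Let $\delta_0$ be a variable, and let $\delta_{i+1}=[\delta_i^{k!},\tilde\delta_i]$, where $\tilde\delta_i$ is a copy of $\delta_i$ in new variables. The word $\delta_s$ is nontrivial and has $2^s$ variables and length at most $(2k!+2)^s$. Both numbers are $n^{o(1)}$. Its values on $H_a$ lie in $\partial^sH_a\le H_b$. Substituting $x^{-l}zx^l$, $l=1,\dots,2^s$, gives a nontrivial element of the normal closure of $z$ in $\langle x,z\rangle$. It is not a power of $x$, and it has the required length.
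\end{proof}

The word $y$ reaches level $0$. After at most $2/\eta+1$ applications of Lemma \ref{reach} we obtain a law of $H$ of length at most $n^{1+c\eta+o(1)}$. It remains to take $\eta<\eps/c$. \qed

\section{Proof of Theorem \ref{nolaw}}

For a transitive $N$-set $Y$ put
$$\varphi(Y)=h(N^Y)-\tfrac\kappa2\log|Y|.$$
Some orbit of the given action has $h(N^Y)=h(N)$, and for this orbit $\varphi(Y)\ge h(N)/2$. Choose $Y$ maximizing $\varphi$ among \emph{all} transitive $N$-sets. It suffices to prove the conclusion in the quotient $N^Y$, so we assume that $N$ is faithful on $Y$. Then $D=h(N)\ge D_0/2$, and every transitive $N$-set $Z$ satisfies
\begin{equation}\label{extremal}
\log\frac{|Y|}{|Z|}\le\frac2\kappa\bigl(D-h(N^Z)\bigr).
\end{equation}

For $0\le t\le D$ put $M_t=\partial^{D-t}N$. Call the orbits of $M_t$ on $Y$ the \emph{$t$-blocks}. They are permuted transitively by $N$, so they have a common size $b_t$, and $M_t$ induces a group of height $t$ on each of them. By Lemma \ref{bounds}a),
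\begin{equation}\label{lower}
b_t\ge2^{t/c}.
\end{equation}
The functions $f$ and $g$ in the next two lemmas take positive integer values and depend only on $k$ and $\kappa$.

\begin{lem}\label{blocks}
There is a function $f$ such that $b_t\le f(t)$.
\end{lem}

\begin{proof}
Put $b=b_t$, and assume that $b>1$. Let $u$ be the largest index with $b_u=b$, and let $Z$ be the set of $u$-blocks. If $u<D$, then $M_{u+1}$ acts nontrivially on $Z$. So in all cases $h(N^Z)\ge D-u$, and \eqref{extremal} gives $\log b\le2u/\kappa$.

The action of $M_u$ on a $u$-block has a primitive quotient of degree between $2$ and $b$. The subgroup $M_t=\partial^{u-t}M_u$ is transitive on this quotient, so $u-t<\lambda(b)$ by Lemma \ref{bounds}b). Hence $\log b\le2(t+\lambda(b))/\kappa$, which bounds $b$ in terms of $t$.
\end{proof}

Let $t\ge2$. For a $t$-block $B$ let $K_B$ be the kernel of the action of $M_t$ on $B$. Call $t$-blocks $B$ and $B'$ \emph{independent} if $M_{t-1}\le K_BK_{B'}$, and \emph{dependent} otherwise. Independence is symmetric and invariant under $N$. It means that every element of $M_{t-1}$ agrees on $B$ with an element of $M_t$ that is trivial on $B'$. Every block is dependent on itself.

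Independence passes to smaller blocks. Indeed, let $2\le u\le t$. If $B$ and $B'$ are independent $t$-blocks, then $\partial^{t-u}K_{B'}$ lies in $M_u$, is trivial on $B'$, and induces on $B$ a group containing $M_{u-1}^B$. So every $u$-block in $B$ is independent of every $u$-block in $B'$.

\begin{lem}\label{degree}
There is a function $g$ such that at most $g(t)$ $t$-blocks are dependent on a given one.
\end{lem}

\begin{proof}
Let $\mathcal K(B)$ be the set of subgroups $K\lhd M_t$ with $K\ge K_B$ and $h(M_t/K)\ge2$. Two blocks $B,B'$ are dependent exactly when $\mathcal K(B)$ and $\mathcal K(B')$ intersect. Put $a=f(t)!$. Then $|M_t/K_B|\le a$ and $|\mathcal K(B)|\le2^a$.

Fix $K\in\mathcal K(B)$. Let $Z$ be the set of its conjugates in $N$, and let $e=h(N^Z)$. The group $\partial^eN$ normalizes $K$, and so acts on the set $M_t/K$ of at most $a$ elements. By Lemma \ref{bounds}a), $\partial^{e+\lfloor c\log a\rfloor}N$ centralizes $M_t/K$. But $M_t=\partial^{D-t}N$ does not, since $M_t/K$ is nonabelian. Hence $D-e\le t+c\log a$, and \eqref{extremal} bounds $|Y|/|Z|$ in terms of $t$.

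There are at most $2^a|Y|$ pairs $(B',K')$ with $K'\in Z\cap\mathcal K(B')$, and all $K'\in Z$ occur equally often. So $K$ belongs to $\mathcal K(B')$ for at most $2^a|Y|/|Z|$ blocks $B'$. Now sum over $K\in\mathcal K(B)$.
\end{proof}

The proof of the next lemma adapts Ab\'ert's argument \cite{Abe05} that groups with separating actions satisfy no law.

\begin{lem}\label{abert}
There is $t_0=t_0(k,\kappa,m)\ge2$ such that, if $D\ge t_0$, then $v$ is not a law of $M_{t_0}$.
\end{lem}

\begin{proof}
Put $t_m=2$, and choose $t_{m-1}<\dots<t_0$ successively so that $t_i>t_{i+1}$ and
$$2^{(t_i-m)/c}>m\,f(t_{i+1})\,g(t_{i+1}).$$
Write $v=v_1\cdots v_l$ as a reduced word, where $l\le m$, and fix $z_0\in Y$. We prove by induction on $i\le l$ that $x$ and $y$ can be given values in $M_{t_0}$ for which the points $z_j=z_0v_1\cdots v_j$, $0\le j\le i$, lie in pairwise independent $t_i$-blocks $B_0,\dots,B_i$. For $i=0$ there is nothing to prove.

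Assume this for some $i<l$. Let $W$ be the subgroup of $M_{t_i}$ acting trivially on $B_0\cup\dots\cup B_{i-1}$. Each $K_{B_j}$ with $j<i$ induces on $B_i$ a group containing $M_{t_i-1}^{B_i}$. The iterated commutator of these normal subgroups lies in $W$. Since $\partial H\le H'$ for every $H$, it follows that $W$ induces on $B_i$ a group containing $M_{t_i-m}^{B_i}$; for $i=0$ this is clear. By \eqref{lower},
$$|z_iW|>m\,f(t_{i+1})\,g(t_{i+1}).$$

For $r\in W$, change the value of one variable so that the letter $v_{i+1}$ takes the value $rv_{i+1}$. The points $z_0,\dots,z_i$ do not change. Indeed, an earlier occurrence of this letter starts at some $z_j$ with $j<i$. An earlier occurrence of its inverse ends at some $z_j$ with $j<i$, because $v$ is reduced. All these points are fixed by $r$.

The new point $z_{i+1}=z_irv_{i+1}$ takes $|z_iW|$ different values. By Lemmas \ref{blocks} and \ref{degree}, at most $m\,f(t_{i+1})\,g(t_{i+1})$ points have a $t_{i+1}$-block dependent on that of one of $z_0,\dots,z_i$. Choose $r$ so as to avoid them. Since independence passes to smaller blocks, this completes the induction. For $i=l$ we get $z_0v\ne z_0$.
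\end{proof}

\begin{lem}\label{move}
Let $t\ge2$. If $D$ is large enough in terms of $k$, $\kappa$ and $t$, then there are $w\in S$ and a $t$-block $B$ such that $B$ and $Bw^{-1}$ are independent.
\end{lem}

\begin{proof}
Suppose not. Let $\Sigma$ be the set of all conjugates of elements of $S\cup S^{-1}$. Then every element of $\Sigma$ sends every $t$-block to a dependent one. So for each $z\in Y$ the set $z\Sigma^2$ meets at most $g(t)^2$ $t$-blocks.

Put $u_0=t$, and choose $u_{i+1}>\max\{u_i,1+c\log f(u_i)\}$. Assume that $D\ge u_{g(t)^2}$. Let $\nu_i$ be the number of $u_i$-blocks that meet $z\Sigma^2$. It does not depend on $z$, because $\Sigma$ is invariant under conjugation. The numbers $\nu_i$ are nonincreasing and lie between $1$ and $g(t)^2$. So $\nu_i=\nu_{i+1}$ for some $i<g(t)^2$. For this $i$, two points of $z\Sigma^2$ in the same $u_{i+1}$-block lie in the same $u_i$-block.

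Let $w\in S$ and $x\in M_{u_{i+1}}$. The points $z$ and $z[w,x]$ belong to $z\Sigma^2$ and to the same $u_{i+1}$-block. Hence $[w,x]$ preserves every $u_i$-block. Thus $M_{u_{i+1}}$ is central in the action of $N$ on the set of $u_i$-blocks, and $M_{u_{i+1}-1}$ acts trivially on this set. It follows that $b_{u_{i+1}-1}\le f(u_i)$, contrary to \eqref{lower} and the choice of $u_{i+1}$.
\end{proof}

Take $D_0$ so large that Lemmas \ref{abert} and \ref{move} apply with $t=t_0+1$, and let $w$ and $B$ be given by Lemma \ref{move}. There are $x_1,x_2\in M_{t-1}$ with $v(x_1,x_2)\ne1$. After conjugating them we may assume that $v(x_1,x_2)$ is nontrivial on $B$. By independence there are $g_1,g_2\in M_t$ that agree with $x_1,x_2$ on $B$ and are trivial on $Bw^{-1}$. Then $[w,g_i]=w^{-1}g_i^{-1}wg_i$ agrees with $x_i$ on $B$. Therefore $v([w,g_1],[w,g_2])\ne1$. \qed

\section{Concluding Remarks}

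The proof does not reach $\beta=1/2$. Each application of a law in Lemma \ref{window} multiplies the bound on the length by slightly more than the ratio of the degrees, and these losses accumulate. Theorem \ref{main} also gives the inequality $\ga_G(n)\ge e^{n^\beta}$ only for infinitely many $n$, because the ranks of the basic quotients of $G$ may form a very sparse set. It would be interesting to remove either limitation.

The growth hypothesis enters the proof of Theorem \ref{rank} only through Lemma \ref{chain}b). The number $1/2$ therefore arises in Theorem \ref{main} for two separate reasons. For nilpotent quotients it comes from the graded group algebra. For basic quotients of large rank $d$ it comes from $d$ irredundant elements of length about $d$, whose subproducts give $2^d$ elements in a ball of radius about $d^2$.

Finally, a residually finite counterexample to the Gap Conjecture with a parameter below $1/2$ must have finite quotients with arbitrarily large nonabelian composition factors. By \cite{EMST26}, Babai's conjecture on the diameters of finite simple groups would give a positive parameter for all residually finite groups. Our argument uses the bound on the composition factors throughout and says nothing about this case.

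\end{document}
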